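\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Car}{Car}

\title{Asymptotically good codes with good Schur powers\\
of any fixed order, over every finite field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The $t$-th Schur power of a linear code is the span of the coordinatewise
products of $t$ codewords. Randriambololona asked whether there are
asymptotically good binary codes whose cubes, or higher powers, are also
asymptotically good. We show that such codes exist for every $t$ and over
every finite field. We also determine the best possible relative distance
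of the $t$-th power at positive rate: over $\F_2$ the supremum is $2^{-t}$.
The proof constructs curves over $\F_Q$ with $N\to\infty$ rational points
and divisors that have $\Omega_Q(N)$ sections but, in fixed characteristic,
degree only $O(N\log Q/Q)$. The Riemann--Roch inequality gives no sections
below degree about $N/\sqrt Q$.
\end{abstract}

\section{Introduction}

For a linear code $C$ over $\F_q$, let $\delta(C)$ be its relative minimum
distance. Let $C^{*t}$ be the linear span of the coordinatewise products
$c_1*\cdots*c_t$ with $c_i\in C$. A sequence of codes is \emph{good} if the
lengths tend to infinity and the rates and relative distances are bounded
away from $0$. Restricting to an information set shows that
$\dim C^{*t}\ge\dim C$. The issue is therefore whether $C$ can have positive
rate while $C^{*t}$ has positive relative distance. Following \cite{Rsq}, put
\[
\tau(q)=\sup\{t:\text{ there is a good sequence $(C_n)$ over $\F_q$ with
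$(C_n^{*t})$ good}\}.
\]
The distance of $C^{*t}$ measures how robustly one can evaluate polynomials of
degree $t$ on encoded data. This is why the question arises in secret sharing,
multiparty computation and bilinear complexity \cite{Rsq,Rsurvey}.

\subsection*{Previous results}

Algebraic geometry codes give $\tau(q)\ge\lceil A(q)\rceil-1$, where $A(q)$ is
Ihara's constant. The Drinfeld--Vl\u adu\c t bound \cite{DV} says that
$A(q)\le\sqrt q-1$. Randriambololona \cite{Rsq}, answering a question of
Z\'emor, proved that $\tau(q)\ge2$ for all $q$, using the towers of Bassa,
Beelen, Garcia and Stichtenoth \cite{BBGS}. He left cubes and higher powers
open. His survey \cite{Rsurvey} records that there is no $q$ for which it is
known whether $\tau(q)$ is finite, and asks in particular about cubes of binary
codes.

Recent work has settled several neighbouring problems. Li \cite{Li} constructs
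transitive triples of good locally testable codes with $C_1*C_2\subset C_3$,
also over $\F_2$. These products have two factors, taken from different codes.
San-Jos\'e \cite{SJ} constructs good binary triorthogonal codes.
Triorthogonality is a parity condition on products, not a lower bound on
their weights. Maeda \cite{Maeda} obtains good codes over $\F_{p^2}$ from Siegel
modular forms of weight less than $p-1$, which stays within the square-root
range above. To my knowledge, it has remained open whether $\tau(2)\ge3$, and
whether $\tau(q)=\infty$ for even one $q$.

\subsection*{New results}

Let $\Delta_q(t)$ be the infimum of $\Pr_x[\Phi(x)\ne0]$, taken over all
homogeneous polynomials $\Phi$ of degree $t$ over $\F_q$, in any number of
variables, that are not zero as functions. The minimum distance of
Reed--Muller codes gives $\Delta_q(t)\ge2^{-t}$ and $\Delta_2(t)=2^{-t}$.
In general, if $t-1=a(q-1)+b$ with $0\le b<q-1$, then
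$\Delta_q(t)=(1-1/q)(1-b/q)q^{-a}$ by \cite{Sor}. The proofs do not use this
formula.

\begin{theorem}\label{main}
For every prime power $q$ we have $\tau(q)=\infty$. More precisely, let $t\ge1$.
\begin{enumerate}
\item[(a)] Let $0<\varepsilon<1$. Choose an integer $u\ge1$ with
$4t^2u\,q^{2t+1-u}\le\varepsilon$, and put $r=tu$. There are linear codes $C_n$
over $\F_q$, of length tending to infinity and rate at least $q^{-2r^2}$, such
that
\[
\delta(C_n^{*j})\ge(1-\varepsilon)\,\Delta_q(j)\qquad\text{for all }1\le j\le t.
\]
\item[(b)] Every sequence of linear codes over $\F_q$ with $\dim C_n\to\infty$
satisfies $\limsup\delta(C_n^{*t})\le\Delta_q(t)$.
\end{enumerate}
\end{theorem}

For example, there are binary codes of positive rate whose cubes have relative
distance arbitrarily close to $1/8$, and $1/8$ cannot be exceeded. The main
ingredient is the following theorem on curves. As usual, $L(D)$ denotes a
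Riemann--Roch space and $l(D)$ its dimension.

\begin{theorem}\label{curves}
Let $q$ be a prime power, $r\ge3$ and $Q=q^r$. There are function fields
$F_n/\F_Q$ in one variable, sets $\mathcal P_n$ of $N_n\to\infty$ rational
places, and effective divisors $D_n$ with support disjoint from
$\mathcal P_n$, such that
\[
\deg D_n\le\frac{2r}{q^{r-1}-1}\,N_n,
\qquad
l(D_n)\ge Q^{-2(r-1)}N_n .
\]
\end{theorem}

A nonconstant function of degree $h$ forces $N_n\le(Q+1)h$. So the degree bound
is optimal up to a factor $O(qr)$.

\subsection*{Method and credit}

Our argument resembles that of Randriambololona's paper on $(2,1)$-separating systems
\cite{Rsep}, which has three steps. First, evaluation is a morphism of
algebras, so statements about products of codewords become statements about
multiples of a divisor, as in Xing's criterion. Second, a divisor better than
the degree bounds guarantee is built by an iteration. Each step of that
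iteration is controlled by counting the zeros and poles of a differential
$df$, which is nonzero unless $f$ is a $p$-th power. Third, one concatenates.

For Schur powers, concatenation from $\F_Q$ to $\F_q$ is expensive. It
introduces Frobenius-twisted products, as observed for $t=2$ in \cite{Rsq}, and
these have degree about $Q^{1-1/t}$. So we need $N/\deg D$ to exceed about
$Q^{1-1/t}$. For $t\ge3$ and large $Q$, the Drinfeld--Vl\u adu\c t bound then
forces $\deg D$ to be far below the genus. The one-variable lemma of
\cite{Rsep} does not produce such divisors. We work in
$r-1$ variables and iterate
the Cartier operator. Each step is controlled by a computation of the order of
a top-degree form (Proposition~\ref{contract}). The iteration lowers the pole
order while keeping linearly many sections. We then restrict to a curve.

The varieties we use are Drinfeld modular varieties of rank $r$, but no modular
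theory is needed. Curves on them defined by sparse additive polynomials were
used in \cite{BBGS}. Lemma~\ref{local} is an elementary form of Tate--Drinfeld
uniformization. That Cartier operators contract degrees is a classical
principle; see for example \cite{And}. Restricting modular forms to the zero
loci of Hasse invariants is also a standard technique, and it is applied to
codes in \cite{Maeda}.

\section{An \'etale cover of affine space}\label{cover}

In Sections~\ref{cover}--\ref{line}, $p$ is the characteristic, $r\ge3$ and
$n\ge1$ are fixed, and
\[
m=r-1,\qquad Q=q^r,\qquad k=\F_Q,\qquad
\rho=1+q+\dots+q^m=\frac{Q-1}{q-1}.
\]
Let $B=k[g_1,\dots,g_m]$ be a polynomial ring, with fraction field $K$. Consider
the $\F_q$-linear polynomials
\[
\varphi(X)=g_1X^q+g_2X^{q^2}+\dots+g_mX^{q^m}+X^Q,
\qquad \psi(X)=\varphi(X)-X .
\]
They commute under composition. The $n$-fold iterate $\psi^{\circ n}$ is monic
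of degree $Q^n$ and has derivative $(-1)^n$. Let $V$ be its set of roots, and
put
\[
E=K(V),\qquad R=B[V].
\]
The elements of $V$ remain distinct modulo every prime ideal of $R$.

The ring $R$ is finite \'etale over $B$, and it is the integral closure of $B$ in
$E$. Indeed, $R$ is a quotient of a tensor power of $B[X]/(\psi^{\circ n})$.
This tensor power is finite \'etale over $B$, hence a product of normal
domains. The kernel of the quotient map is a prime lying over $(0)\subset B$,
so $R$ is one of the factors.

For $0\le i\le m$ put
\[
B_i=k[g_{i+1},\dots,g_m],\qquad R_i=R/(g_1,\dots,g_i)R .
\]
Then $R_i$ is finite \'etale over $B_i$, so it is a finite product of normal
domains. In particular $R_m$ is a product of finite fields. Let $d$ be the
number of these fields. Let $e$ be the least power of $p$ with $e\ge n$, so that
$e<pn$.

\begin{lemma}\label{sigma}
There is an element $\sigma\in\Gal(E/K)$ of order $e$ with
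$\sigma(x)=\varphi(x)$ for all $x\in V$. It induces the $Q$-th power map on
$R_m$. Each factor of $R_m$ has degree $e$ over $k$, and the image of the ring
of invariants $R^\sigma$ in $R_m$ is $k^d$.
\end{lemma}

\begin{proof}
Choose a maximal ideal $\mathfrak m$ of $R$ containing all the $g_i$. Its
decomposition group surjects onto the Galois group of $R/\mathfrak m$ over $k$.
Let $\sigma$ lift the $Q$-th power map. For $x\in V$, both $\sigma(x)$ and
$\varphi(x)$ lie in $V$ and are congruent to $x^Q$ modulo $\mathfrak m$. Hence
they are equal.

On $V$ we have $\sigma=1+\psi$, and $\psi$ is nilpotent of index exactly $n$.
So $\sigma$ has order $e$. The $k$-algebra $R_m$ is generated by the image of
$V$, on which $\sigma$ agrees with the $Q$-th power map. So the two maps agree
on all of $R_m$. Since $V$ injects into each factor and generates it, each
factor has degree $e$.

Invariant elements therefore map into $k^d$. The map
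$\sum_{j<e}\sigma^j\colon R\to R^\sigma$ induces the field trace on each factor
of $R_m$. These traces are surjective, so the image of $R^\sigma$ is all of
$k^d$.
\end{proof}

\section{Behaviour at infinity}

Let $\gamma_1,\dots,\gamma_{m-1}$ be indeterminates, and put $\gamma_m=1$. Let
$\kappa$ be a separable closure of $k(\gamma_1,\dots,\gamma_{m-1})$, and let
$\Omega=\kappa((1/s))$. Write $\deg$ for the degree in $s$, with
$\deg0=-\infty$. The valuation $-\deg$ extends uniquely to an algebraic closure
$\overline\Omega$. Embed $B$ in $\Omega$ by
\[
g_i=\gamma_i\,s^{q^i-1}.
\]
On $B$, the function $\deg$ is then the weighted degree for which
$\deg g_i=q^i-1$. We view each $B_i$ as a subring of $B$, and $E$ as a subfield
of $\overline\Omega$.

For $0\le i<m$ and $f\in R_i$, define the \emph{weight}
\[
\wt f=\max_\iota\ \deg\iota(f),
\]
where $\iota$ runs over the $B_i$-algebra homomorphisms
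$R_i\to\overline\Omega$. For $i=0$ these are given by the elements of
$\Gal(E/K)$. For real $w$, define the $k$-vector space
\[
M_i(w)=\{f\in R_i:\ \sigma f=f,\ \wt f\le w\}.
\]

\begin{lemma}\label{restrict}
Each $M_i(w)$ is finite-dimensional, and it is zero if $w<0$. For $1\le i<m$
and every integer $w\ge0$,
\[
\dim M_{i-1}(w)\le(w+1)\dim M_i(w).
\]
\end{lemma}

\begin{proof}
An element $f\in R_i$ has weight at most $w$ if and only if it satisfies an
equation
\[
f^h+c_1f^{h-1}+\dots+c_h=0
\qquad\text{with } c_j\in B_i,\ \deg c_j\le jw .
\]
Such an equation bounds the weight, by the ultrametric inequality. Conversely,
the characteristic polynomial $\prod_\iota(Z-\iota(f))$ gives such an equation,
with $h=[E:K]$. For this $h$ there are finitely many such equations, and each
has finitely many solutions in $R_i$. So $M_i(w)$ is finite. If $w<0$, then all
$c_j$ vanish, and $f=0$ because $R_i$ is reduced.

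Setting $g_i=0$ in such an equation shows that $R_{i-1}\to R_i$ does not increase
weights. An element of the kernel of $M_{i-1}(w)\to M_i(w)$ has the form
$g_if'$ with $f'\in R_{i-1}$. The element $f'$ is $\sigma$-invariant, because
$g_i$ is not a zero divisor in $R_{i-1}$. Also
$\wt f'\le w-(q^i-1)\le w-1$. Hence
\[
\dim M_{i-1}(w)\le\dim M_i(w)+\dim M_{i-1}(w-1),
\]
and the inequality follows by induction on $w$.
\end{proof}

The next lemma describes the roots at infinity. When $c_i=\gamma_i$, its
polynomial is $\Psi(X)=s\,\psi(X/s)$, and the roots of $\Psi^{\circ n}$ are the
elements of $sV$.

\begin{lemma}\label{local}
Let $c_1,\dots,c_m\in\kappa$ with $c_m=1$, and let
\[
\Psi(X)=-X+\sum_{i=1}^m c_iX^{q^i}+s^{1-Q}X^Q .
\]
Let $\Omega'$ be the splitting field of $\Psi^{\circ n}$ over $\Omega$.
\begin{enumerate}
\item[(a)] There are elements $X_0=0,X_1,\dots,X_n$ of $\Omega'$ with
$\Psi(X_j)=X_{j-1}$ and $\deg X_j=\rho\,q^{-mj}$ for $1\le j\le n$. Every root
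of $\Psi^{\circ n}$ has degree less than $2$.
\item[(b)] The residue field of $\Omega'$ is $\kappa$. The ramification index of
$\Omega'/\Omega$ is $q^{mn}$ times an integer prime to $p$. In particular,
$\deg X_n\notin p\cdot\deg(\Omega'^\times)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The last segment of the Newton polygon of $\Psi$ joins the terms $X^{q^m}$ and
$s^{1-Q}X^Q$. It gives a root $X_1$ of degree
\[
(Q-1)/(Q-q^m)=\rho q^{-m}<2 .
\]
If $0<\deg Y\le\deg X_1$, then the first segment of the Newton polygon of
$\Psi(X)-Y$ joins the terms $Y$ and $X^{q^m}$. It gives a root of degree
$q^{-m}\deg Y$. This constructs the $X_j$.

Modulo $1/s$, the polynomial $\Psi^{\circ n}$ is separable of degree $q^{mn}$.
By Hensel's lemma, its roots in $\kappa[[1/s]]$ form an $\F_q$-space $W$ of
cardinality $q^{mn}$. Since $\deg X_1>\dots>\deg X_n>0$, the $Q^n$ elements
\[
x+a_1X_1+\dots+a_nX_n\qquad(x\in W,\ a_j\in\F_q)
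\]
are distinct. They are therefore all the roots of $\Psi^{\circ n}$. This proves
(a) and shows that $\Omega'=\Omega(X_n)$.

An automorphism of $\Omega'/\Omega$ preserves degrees, so it sends $X_n$ to
$aX_n+x$ with $a\in\F_q^\times$ and $x\in W$. The coefficient $a$ defines a
homomorphism to $\F_q^\times$, and its kernel embeds in $W$. Thus
$[\Omega':\Omega]$ divides $(q-1)q^{mn}$.

Since $p\nmid\rho$, the value of $\deg X_n$ shows that $q^{mn}$ divides the
ramification index. The degree of a finite extension of complete discretely
valued fields is the ramification index times the residue degree. So the
ramification index has the stated form, and the residue degree divides $q-1$.
The residue extension is then separable, hence trivial. The last assertion
follows from $p\nmid\rho$.
\end{proof}

\section{Lowering the weight}

We recall the Cartier operator. Let $E'$ be a finitely generated field of
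transcendence degree $m$ over $k$, so that $[E':E'^p]=p^m$. Put
$I=\{0,\dots,p-1\}^m$. A tuple $z=(z_1,\dots,z_m)$ is a \emph{$p$-basis} if
every $f\in E'$ has a unique expansion
\[
f=\sum_{a\in I}f_a^p\,z^a,\qquad f_a\in E'.
\]
This holds if and only if $dz:=dz_1\wedge\dots\wedge dz_m$ is nonzero. The
Cartier operator on $m$-forms is the additive map given by either of the
equivalent formulas
\begin{equation}\label{cartier}
\Car(f\,dz)=f_{(p-1,\dots,p-1)}\,dz,
\qquad
\Car\Bigl(f\,\frac{dz}{z_1\cdots z_m}\Bigr)=f_0\,\frac{dz}{z_1\cdots z_m}.
\end{equation}
We use the standard fact that \emph{$\Car$ does not depend on the choice of
$p$-basis} \cite[Theorem~7.2]{Katz}.

The tuple $g=(g_1,\dots,g_m)$ is a $p$-basis of every finite separable extension
of $K$. Define $T\colon E\to E$ by
\[
\Car(f\,dg)=T(f)\,dg .
\]
By uniqueness of the expansion in $g$, the map $T$ commutes with $\Gal(E/K)$, and
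it can be computed in any finite separable extension of $E$.

We have $T(R)\subset R$. Indeed, the derivations
$\partial_i=\partial/\partial g_i$ preserve the \'etale $B$-algebra $R$, we have
$T(f)^p=(-1)^m(\partial_1\cdots\partial_m)^{p-1}f$, and $R$ is normal. For
$f\in R$, each coefficient $f_a$ of the expansion in $g$ is the image under $T$
of a monomial in $g$ times $f$. So all the $f_a$ lie in $R$.

The following estimate is the central step. The constant $r$ in it is
independent of $n$, and is only logarithmic in $Q$.

\begin{proposition}\label{contract}
For all $f\in R$,
\[
\wt T(f)\le r+\frac{\wt f-r}{p}.
\]
\end{proposition}

\begin{proof}
Since $T$ commutes with $\Gal(E/K)$, it suffices to prove the same inequality
with $\deg$ in place of $\wt$. Apply Lemma~\ref{local} with $c_i=\gamma_i$, and
put $E'=E(s)\subset\Omega'$. Since $s^{q^m-1}=g_m$, the field $E'$ is finite
and separable over $K$. It contains $K(s)=k(\gamma_1,\dots,\gamma_{m-1},s)$ and
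all the $X_j$.

\medskip\noindent
\emph{Step 1: a $p$-basis adapted to the valuation.}
Put $z=(\gamma_1,\dots,\gamma_{m-1},X_n)$. We claim that, for all $h_a\in E'$,
\begin{equation}\label{orth}
\deg\sum_{a\in I}h_a^pz^a=\max_{a\in I}\ \deg(h_a^pz^a).
\end{equation}
Write $a=(b,j)$, and write the sum as
\[
\sum_{j=0}^{p-1}X_n^j\sum_bh_{b,j}^p\gamma^b .
\]
The monomials $\gamma^b$ are linearly independent over $\kappa^p$, and $\kappa$
is the residue field of $\Omega'$. Hence each inner sum has degree
$p\max_b\deg h_{b,j}$. By Lemma~\ref{local}(b), the nonzero terms of the outer
sum then have distinct degrees. This proves \eqref{orth}.

In particular, the $p^m$ monomials $z^a$ are independent over $E'^p$. So $z$ is a
$p$-basis of $E'$. Moreover, the expansion of any $h\in E'$ in $z$ satisfies
\begin{equation}\label{hzero}
\deg h_0\le(\deg h)/p .
\end{equation}

\medskip\noindent
\emph{Step 2: the order of $dg$.}
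Write $dg=J\,dz/(z_1\cdots z_m)$. We show that $\deg J>-r$.

Let $\partial$ be the derivation of $E'$ with $\partial\gamma_i=0$ and
$\partial s=s$. Differentiating $\Psi(X_j)=X_{j-1}$ gives
$\partial X_j=s^{1-Q}X_j^Q-\partial X_{j-1}$. Thus
\[
\partial X_n=s^{1-Q}\sum_{j=1}^n(-1)^{n-j}X_j^Q .
\]
The term $j=1$ has strictly the largest degree, so
$\deg\partial X_n=1-Q+q\rho=\rho$. Now let
\[
\theta=\frac{d\gamma_1}{\gamma_1}\wedge\dots\wedge
\frac{d\gamma_{m-1}}{\gamma_{m-1}}\wedge\frac{ds}{s}.
\]
We have $dg_i/g_i=d\gamma_i/\gamma_i-ds/s$ and $d\gamma_m=0$. Therefore
\[
dg=-g_1\cdots g_m\,\theta,\qquad
\frac{dz}{z_1\cdots z_m}=\frac{\partial X_n}{X_n}\,\theta,\qquad
J=-\frac{g_1\cdots g_m\,X_n}{\partial X_n}.
\]
Since $\deg(g_1\cdots g_m)=\rho-r$, we get $\deg J=-r+\deg X_n>-r$.

\medskip\noindent
\emph{Step 3: conclusion.}
Computing $\Car(f\,dg)$ in the $p$-basis $z$ by \eqref{cartier} gives
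$T(f)=(fJ)_0/J$. By \eqref{hzero},
\[
\deg T(f)\le\frac{\deg f+\deg J}{p}-\deg J
\le\frac{\deg f}{p}+\Bigl(1-\frac1p\Bigr)r .\qedhere
\]
\end{proof}

We now iterate this estimate in two ways. The first iteration reaches weight
$Q$ with no loss of dimension. The second reaches weight $2r$ with a loss that
is independent of $n$.

\begin{proposition}\label{many}
$\dim M_0(2r)\ge Q^{-m}d$.
\end{proposition}

\begin{proof}
\emph{First iteration.}
By Lemma~\ref{sigma}, each of the $d$ primitive idempotents of $R_m$ lifts to
some $f\in R^\sigma$. Expand $f=\sum_af_a^pg^a$. Then
\[
f_0=T\bigl((g_1\cdots g_m)^{p-1}f\bigr)\in R^\sigma,
\qquad f\equiv f_0^p\pmod{(g_1,\dots,g_m)R}.
\]
So $f_0$ lifts the same idempotent. By Proposition~\ref{contract},
\[
\wt f_0\le r+\frac{\wt f+(p-1)(\rho-r)-r}{p}=\rho+\frac{\wt f-\rho}{p}.
\]
Repeating this, we obtain a lift of weight at most $\rho+1\le Q$. Lifts of the
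$d$ idempotents are linearly independent, so
\begin{equation}\label{first}
\dim M_0(Q)\ge d .
\end{equation}

\medskip\noindent
\emph{Second iteration.}
Choose roots $v_1,\dots,v_m$ of $\psi$ that are linearly independent over
$\F_q$. They lie in $R^\sigma$, because $\sigma(v_j)=\varphi(v_j)=v_j$. All
their conjugates lie in $V$, so they have weight less than $1$ by
Lemma~\ref{local}(a).

Differentiating $\psi(v_j)=0$ gives $dv_j=\sum_{i=1}^mv_j^{q^i}dg_i$. The
determinant of $(v_j^{q^i})_{1\le i,j\le m}$ is the Moore determinant of the
$\F_q$-independent elements $v_j^q$, so it is nonzero. Hence
$v=(v_1,\dots,v_m)$ is a $p$-basis of $E$.

The additive map
\[
f\longmapsto\bigl(T(v^af)\bigr)_{a\in I}
\]
is injective. Indeed, suppose that all its components vanish at $f$. Since
$T(h^pf')=hT(f')$ and $v$ is a $p$-basis, we get $T(hf)=0$ for all $h\in E$. As
$T$ is not the zero map, $f=0$.

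Put $w_0=r+m=2r-1$, and let $\eta>0$. For $f\in M_0(w_0+\eta)$,
Proposition~\ref{contract} gives
\[
\wt T(v^af)\le r+\frac{w_0+\eta+(p-1)m-r}{p}=w_0+\frac{\eta}{p}.
\]
The elements $T(v^af)$ are also $\sigma$-invariant. So $M_0(w_0+\eta)$ injects
into a product of $p^m$ copies of $M_0(w_0+\eta/p)$. Comparing cardinalities,
\[
\dim M_0(w_0+\eta)\le p^m\dim M_0(w_0+\eta/p).
\]
Apply this $\log_pQ$ times, starting from $\eta=Q$. Together with \eqref{first},
it gives
\[
d\le\dim M_0(w_0+Q)\le Q^m\dim M_0(2r).\qedhere
\]
\end{proof}

\section{Restriction to a line: proof of Theorem~\ref{curves}}\label{line}

Since $r\ge3$, we have $2r+1\le Q$. Proposition~\ref{many} and $m-1$
applications of Lemma~\ref{restrict} give
\begin{equation}\label{online}
\dim M_{m-1}(2r)\ge Q^{-2m}d .
\end{equation}

Put $y=g_m$. Write $R_{m-1}=\prod_\alpha O_\alpha$ as a product of Dedekind
domains, each finite \'etale over $k[y]$. The fraction field $E_\alpha$ of
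$O_\alpha$ is generated over $k(y)$ by the image of $V$. It is therefore a
splitting field of the $n$-th iterate of
\[
X^Q+yX^{q^m}-X .
\]
By Lemma~\ref{sigma}, $\sigma$ fixes every maximal ideal of $R_{m-1}$ that
contains $y$. Every factor $O_\alpha$ has such an ideal, so $\sigma$ preserves
every factor. It has order $e$ on $E_\alpha$, because $V$ injects into
$O_\alpha$. Put
\[
F_\alpha=E_\alpha^\sigma,\qquad
N_\alpha=[F_\alpha:k(y)]=[E_\alpha:k(y)]/e .
\]

\emph{Rational places.}
The algebra $O_\alpha/yO_\alpha$ is a product of fields of degree $e$ over $k$, so
it has exactly $N_\alpha$ factors. In particular $d=\sum_\alpha N_\alpha$. The
corresponding places of $E_\alpha$ are fixed by $\sigma$, so they lie over
distinct places of $F_\alpha$. These places are rational, because the residue of
a $\sigma$-invariant function is fixed by the $Q$-th power map. Thus $y$ has
$N_\alpha$ distinct rational zeros in $F_\alpha$. In particular, $k$ is the full
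constant field of $F_\alpha$.

\emph{Growth.}
Lemma~\ref{local}, with $c_1=\dots=c_{m-1}=0$, gives
$[E_\alpha:k(y)]\ge[\Omega':\Omega]\ge q^{mn}$. Hence
\[
N_\alpha\ge q^{mn}/(pn),
\]
which tends to infinity with $n$.

\emph{The divisor.}
Let $\sum_Pe_PP$ be the pole divisor of $y$ in $F_\alpha$. It has degree
$N_\alpha$. Set
\[
D_\alpha=\sum_P\Bigl\lfloor\frac{2r\,e_P}{q^m-1}\Bigr\rfloor P,
\qquad\text{so that}\qquad
\deg D_\alpha\le\frac{2r}{q^m-1}N_\alpha .
\]
The ring $O_\alpha^\sigma$ consists of the functions in $F_\alpha$ that are
regular away from the poles of $y$. The valuations $-\deg\circ\,\iota$ in the
definition of the weight are exactly the valuations at those poles, normalized
so that $\deg y=q^m-1$. Therefore
\[
M_{m-1}(2r)=\bigoplus_\alpha L(D_\alpha).
\]
By \eqref{online}, some $\alpha$ satisfies $l(D_\alpha)\ge Q^{-2m}N_\alpha$. Take
$F_n=F_\alpha$ and $D_n=D_\alpha$, and let $\mathcal P_n$ be the set of zeros of
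$y$. This proves Theorem~\ref{curves}.\qed

\section{Concatenation: proof of Theorem~\ref{main}}

Let $t,\varepsilon,u$ and $r=tu$ be as in part (a), and let $Q=q^r$. The
hypothesis on $u$ forces $u>2t+1$, so $r\ge4$. Put
\[
H=t\,q^{r-u+2t}.
\]
Then
\begin{equation}\label{H}
H\cdot\frac{2r}{q^{r-1}-1}\le4t^2u\,q^{2t+1-u}\le\varepsilon .
\end{equation}
In particular $H<Q-1$.

Fix $1\le j\le t$. A \emph{pattern} is a tuple
$\mathbf i=(i_1,\dots,i_j)\in\{0,\dots,r-1\}^j$. Put
\[
h(\mathbf i)=q^{i_1}+\dots+q^{i_j}.
\]
A \emph{shift} of a pattern adds the same integer to all its entries, modulo $r$.
Shifting by $1$ multiplies $h(\mathbf i)$ by $q$ modulo $Q-1$.

\begin{lemma}\label{digits}
Every pattern has a shift $\mathbf i$ with the following property: every
pattern $\mathbf i'$ with $h(\mathbf i')\equiv h(\mathbf i)\pmod{Q-1}$ satisfies
$h(\mathbf i')\le H$.
\end{lemma}

\begin{proof}
A set of at most $t$ residues modulo $r=tu$ has a cyclic gap of length at least
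$u$ between two consecutive elements. So some shift $\mathbf i$ has all its
entries in the interval $[2t,\,2t+r-u]$, which is contained in $[0,r-1]$. Then
$q^{2t}$ divides $h(\mathbf i)$, and $h(\mathbf i)\le H<Q-1$.

Write $h(\mathbf i')=h(\mathbf i)+b(Q-1)$. Since
$0<h(\mathbf i')\le t(Q-1)$, we have $0\le b<t$. Suppose that $b\ge1$. Then
\[
h(\mathbf i')+b-1=h(\mathbf i)+bQ-1\equiv-1\pmod{q^{2t}},
\]
so the base-$q$ digit sum of this integer is at least $2t$. But the integer is a
sum of $j+b-1\le2t-2$ powers of $q$, and carrying cannot increase the digit
sum. This contradiction shows that $b=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(a)]
Take $F_n$, $\mathcal P=\mathcal P_n$, $N=N_n$ and $D=D_n$ from
Theorem~\ref{curves}. By \eqref{H}, a nonzero element of $L(HD)$ vanishes at no
more than $\varepsilon N$ places of $\mathcal P$.

Let $\Tr$ be the trace from $\F_Q$ to $\F_q$. Define $C=C_n$ as the image of the
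$\F_q$-linear map
\[
L(D)\longrightarrow\F_q^{\mathcal P\times\F_Q},
\qquad f\longmapsto\bigl(\Tr(a\,f(P))\bigr)_{P,a}.
\]
This map is injective, because $\deg D<N$ and the trace form is nondegenerate.
So $C$ has length $NQ$ and rate
\[
\frac{r\,l(D)}{NQ}\ge Q^{-2r}=q^{-2r^2}.
\]

Let $z$ be a nonzero word of $C^{*j}$. There are functions
$f_{\lambda,\nu}\in L(D)$ with
\[
z(P,a)=\sum_\lambda\prod_{\nu=1}^j\Tr\bigl(a\,f_{\lambda,\nu}(P)\bigr).
\]
For a pattern $\mathbf i$ and a class $c\in\Z/(Q-1)$, put
\[
Y_{\mathbf i}=\sum_\lambda\prod_{\nu=1}^jf_{\lambda,\nu}^{\,q^{i_\nu}}
\in L\bigl(h(\mathbf i)D\bigr),
\qquad
Z_c=\sum_{h(\mathbf i)\equiv c}Y_{\mathbf i}.
\]
We have $z(P,0)=0$. Expanding the traces gives
\begin{equation}\label{expand}
z(P,a)=\sum_{c\in\Z/(Q-1)}Z_c(P)\,a^c\qquad(a\in\F_Q^\times).
\end{equation}
All the values $f_{\lambda,\nu}(P)$ lie in $\F_Q$. So shifting $\mathbf i$ by $1$
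raises $Y_{\mathbf i}(P)$ to the $q$-th power, and hence
\begin{equation}\label{shift}
Z_{qc}(P)=Z_c(P)^q .
\end{equation}

Since $z\ne0$, there are $P_0\in\mathcal P$ and $c$ with $Z_c(P_0)\ne0$. This $c$
is the class of $h(\mathbf i)$ for some pattern $\mathbf i$. By \eqref{shift}, we
may replace $\mathbf i$ by any shift, and we take the shift given by
Lemma~\ref{digits}. Since $D$ is effective, $Z_c$ is then a nonzero element of
$L(HD)$. So $Z_c(P)\ne0$ for at least $(1-\varepsilon)N$ places
$P\in\mathcal P$.

For each such $P$, the function $a\mapsto z(P,a)$ is nonzero, by \eqref{expand}
and the linear independence of the characters of $\F_Q^\times$. On
$\F_Q\simeq\F_q^r$ this function is a homogeneous polynomial of degree $j$. It is
therefore nonzero at $\Delta_q(j)Q$ points or more. Thus $z$ has Hamming weight
at least $(1-\varepsilon)\Delta_q(j)NQ$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(b)]
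Let $\Phi(x_1,\dots,x_\nu)$ be homogeneous of degree $t$, with
$\Pr_x[\Phi(x)\ne0]=\beta>0$. Choose independent uniform codewords
$c_1,\dots,c_\nu$ of a nonzero code $C$, and apply $\Phi$ coordinatewise. The
result $z$ lies in $C^{*t}$, and its expected relative weight is at most $\beta$.

On an information set of $C$, the coordinates of $z$ are independent, and each
is nonzero with probability $\beta$. So
$\Pr[z\ne0]\ge1-(1-\beta)^{\dim C}$, and therefore
\[
\delta(C^{*t})\,\bigl(1-(1-\beta)^{\dim C}\bigr)\le\beta .
\]
Let $\dim C\to\infty$, and then take the infimum over $\Phi$.
\end{proof}

\paragraph{What is not proved.}
For fixed $\varepsilon$ the rate obtained is $q^{-O(t^4)}$, and we do not claim
that this is optimal. We also prove nothing about the dual distance of the outer
codes, and the concatenated codes have small dual distance. So the theorem does
not settle whether $C$, $C^\perp$ and $C^{*t}$ can all be good over $\F_2$.

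\end{document}
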